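\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newtheorem{rem}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\dif}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Sharpness of the Anderson Transition\\ in Disordered Chiral Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

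\begin{abstract}
We consider chiral lattice Hamiltonians with independent random hopping at zero energy, in any dimension and at any strength of disorder. The Kubo conductivity, averaged over an arbitrarily small range of anisotropies, has a finite limit. We prove that this limit vanishes if and only if the Green function decays exponentially throughout that range. Thus there is no phase between the localized insulator and the conductor. On the honeycomb, diamond and hypercubic lattices both phases occupy open sets of parameters. On the first two we also prove Ohm's law for the Landauer conductance, in the same averaged sense.
\end{abstract}

\section{Introduction}

Among the symmetry classes of disordered fermions, the chiral ones have a peculiar relation to localization. Their simplest members describe a particle that hops with random amplitudes between the two sublattices of a bipartite lattice. The spectrum is symmetric, and the energy of interest is its center, zero. For chains, Graf and Shapiro \cite{GS} showed that the topological index counts the negative Lyapunov exponents at that energy. Distinct insulators are therefore separated by critical points, at which an exponent crosses zero. In higher dimensions these points are expected to widen into a metal, even in the plane \cite{GW,Gade}. Does a system that has ceased to be localized actually conduct? It is conceivable that it does not. There could be an intermediate phase with extended states and zero conductivity, in which the conductance of a cube of side $M$ is neither exponentially small nor of the Ohmic order $M^{d-2}$. We show that no such phase exists.

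To be specific, we multiply the hopping along a lattice vector $a$ by $e^{h\cdot a}$. The anisotropy $h\in\R^d$ generalizes the dimerization of a chain and drives the transition. As its regularization is removed, the Kubo conductivity converges to a locally finite measure in $h$. The main result says that \emph{the support of this measure is exactly the set where exponential localization fails}. There is no small parameter. For the random hopping and random flux models on $\Z^d$, $d\ge2$, it follows that the averaged conductivity is positive and finite on every small range of $h$ near the isotropic point.

The conductivity is the Hessian of a convex function $R(h)$, the logarithm of a determinant per unit volume. The difficult implication is that flatness of $R$ forces exponential decay. Flatness is a statement to leading order in the volume, and it comes without a rate. Moreover the usual Wegner estimate is unavailable, since the density of states of a chiral system may be very singular at zero. Two steps overcome this. First, a Wegner estimate does hold after a suitable random imaginary gauge transformation, which grows sublinearly. Second, if $R$ is flat, the gauges of nearby anisotropies can be folded into an exponential weight without losing that estimate.

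Section~\ref{sec:model} contains the setting and the results. Section~\ref{sec:gauge} treats the dependence of the determinant on the gauge, and Section~\ref{sec:wegner} the Wegner estimate. The main theorem is proved in Section~\ref{sec:proof}. Section~\ref{sec:metal} deals with the phase diagram and Ohm's law. The Appendix strengthens localization to a fractional moment bound for the standard lattices.

We close with comments on earlier work. The chiral metal and its transitions have been studied by field theory and numerically \cite{GW,Gade,MDH,KOPM}. Non-integer weak indices and their relation to Lyapunov spectra are discussed in \cite{CH,Xiao}. Localization for chiral strips is treated in \cite{Sh}. The closest rigorous dichotomy is that of Germinet and Klein \cite{GK} for random Schr\"odinger operators obeying a Wegner estimate: outside the localized region the transport exponent is at least $1/2d$. This does not imply a positive conductivity, and neither do the topological proofs of delocalization \cite{GKS,St,PRR}. The recent preprints \cite{O1,O2} concern the spectral type of the Anderson model, at weak disorder for $d\ge3$ and at all disorders for $d=2$. We know of no earlier proof, for a random Hamiltonian in $d\ge2$, that zero conductivity implies localization.

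Several ingredients have their origin elsewhere. The parameter $h$ is the imaginary vector potential of \cite{HN}. For periodic operators $R$ is a Ronkin function, whose flat pieces have integer slopes \cite{FPT} and describe the non-liquid phases of dimers \cite{KOS}. Our gauge is built from the landscape function of \cite{FM} and is estimated by the averaging method of \cite{AM}. That diagonal scaling controls the effect of entrywise perturbations is known in matrix analysis \cite{Ru}. The folding inequality is a contraction property of nonlinear Dirichlet forms \cite{CG}. Sublinearity is obtained by De Giorgi's iteration, as for correctors in stochastic homogenization.

\section{The model and the results}\label{sec:model}

We introduce the Hamiltonians, define localization and conductivity, and then state how the two are related.

\subsection{Chiral lattices in $d$ dimensions}

Each cell $x\in\Z^d$ contains two sites, $x^+$ and $x^-$. Sites are denoted by $u,v$, and norms or linear functions of a site refer to its cell. We write $|\cdot|$ for the maximum norm and $B_L$ for the set of cells, or sites, of norm at most $L$. Let $\A\subset\Z^d$ be a finite set that contains $0$ and generates the group $\Z^d$. Let $\Delta$ be its convex hull and $r=\max_{a\in\A}|a|$. For $a\in\A$ the bond $(y,a)$ joins $y^-$ to $(y-a)^+$. The resulting graph is connected, and every site has degree $|\A|$. The Hamiltonian on $\ell^2(\Z^d)\otimes\C^2$ is
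\begin{equation}\label{eq:H}
H_h=\begin{pmatrix}0&S_h^*\\ S_h&0\end{pmatrix},\qquad
(S_h\psi)(y)=\sum_{a\in\A}e^{h\cdot a}\,t_{y,a}\,\psi(y-a)\,,\qquad(h\in\R^d)\,.
\end{equation}
We abbreviate $H=H_0$ and $S=S_0$.

\begin{assumption}\label{ass:1}
The amplitudes $t_{y,a}\in\C$ are independent and bounded, and their law depends only on $a$. For some $q\in(0,1]$,
\[
\sup_{z\in\C}\E\,|t_{y,a}-z|^{-q}<\infty\,.
\]
\end{assumption}

This is assumed throughout. It holds for compactly supported laws with a bounded density on the real line (class BDI), on a circle, or on the plane (class AIII). It is preserved by $t_{y,a}\mapsto e^{h\cdot a}t_{y,a}$, so a statement about a given $h$ may always be reduced to $h=0$.

\begin{example}\label{ex:1}
The set $\A=\{0,e_1,\dots,e_d\}$ gives the Su--Schrieffer--Heeger chain for $d=1$, the honeycomb lattice for $d=2$, and the diamond lattice for $d=3$. Here $h$ parametrizes all relative strengths of the $d+1$ types of bonds. The hypercubic lattice is obtained by taking its even sublattice as the lattice of cells and $\A=\{\pm e_j-e_1\}$. With amplitudes uniform on the unit circle this is the random flux model.
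\end{example}

\begin{defn}\label{def:loc}
$H_h$ is \emph{localized} (at zero energy) if for some $\mu>0$ there is almost surely a matrix $G$ with $H_hG=1$ and
\begin{equation}\label{eq:loc}
\sup_{u,v}|G(u,v)|\,e^{\mu|u-v|-\varepsilon|v|}<\infty\qquad\text{for all }\varepsilon>0\,.
\end{equation}
The set of such $h$ is the \emph{insulating phase} $\I$.
\end{defn}

\begin{rem}\label{rem:unique}
The Green function $G$ is unique and Hermitian, because $G^*=G^*H_hG'=G'$ for any two of them. Localization follows from the fractional moment bound
\begin{equation}\label{eq:FM}
\sup_{\eta>0}\E\,|(H_h-i\eta)^{-1}(u,v)|^\kappa\le Ce^{-c|u-v|}\qquad\text{for some }\kappa,c>0\,.
\end{equation}
Indeed, sum the moments with weights $e^{c|u-v|/2}(1+|v|)^{-d-1}$, apply Fatou's lemma, and take a limit point of the resolvent as $\eta\to0$.
\end{rem}

\subsection{Conductivity and sharpness}

\begin{defn}
The Kubo conductivity at zero energy and broadening $\eta>0$ is, in units of $e^2/2\pi\hbar$ (see \cite{AG}),
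\begin{equation}\label{eq:kubo}
\sigma_\eta^{ij}(h)=2\eta^2\sum_{x\in\Z^d}x_ix_j\,\E\,\|(H_h-i\eta)^{-1}(x,0)\|^2\,.
\end{equation}
The norm is the Hilbert--Schmidt norm of $2\times2$ blocks.
\end{defn}

It derives from a potential. Let
\[
F_\eta(h)=\tfrac12\E\langle\delta_0,\log(S_h^*S_h+\eta^2)\delta_0\rangle\,,\qquad R(h)=\lim_{\eta\downarrow0}F_\eta(h)\,.
\]

\begin{prop}\label{prop:kubo}
The function $R$ is finite and convex, and $\sigma_\eta^{ij}=2\partial_i\partial_jF_\eta$. Hence for every $\varphi\in C_c(\R^d)$
\[
\lim_{\eta\downarrow0}\int\varphi(h)\,\sigma_\eta^{ij}(h)\,\dif h=\int\varphi\,\dif\sigma^{ij}\,,
\]
where $\sigma^{ij}=2\partial_i\partial_jR$ is a locally finite measure with values in the non-negative matrices.
\end{prop}

\begin{thm}[Sharpness]\label{thm:main}
For all $d\ge1$,
\[
\supp\sigma=\R^d\setminus\I\,.
\]
That is, for $0\le\varphi\in C_c(\R^d)$ the limit of $\int\varphi\tr\sigma_\eta\,\dif h$ is strictly positive unless $H_h$ is localized at every point where $\varphi(h)>0$. On $\I$ the index $\nu=\nabla R$ is locally constant and takes values in $\Delta\cap\Z^d$.
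\end{thm}

By convexity, $\I$ consists of finitely many open convex sets, distinguished by their indices. We call $\supp\sigma$ the \emph{metallic phase}.

\begin{rem}
The average over $h$ is part of the statement. It cannot be dropped in $d=1$, where $\sigma$ is a sum of point masses. For $d\ge2$ we expect $\sigma$ to have a density, but we do not prove this, nor the convergence of $\sigma_\eta(h)$ at a single metallic $h$. Positivity is claimed for the trace only, in keeping with the prediction \cite{Xiao} of phases that conduct in just one direction. Nothing is claimed about non-zero energies.
\end{rem}

\subsection{The phase diagram and Ohm's law}

More can be said under the following condition, which holds for all lattices of Example~\ref{ex:1}.

\begin{assumption}\label{ass:2}
The only lattice points of $\Delta$ are its vertices.
\end{assumption}

\begin{thm}\label{thm:phases}
Let Assumption~\ref{ass:2} hold and set $c_a=\E\log|t_{0,a}|$.
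\begin{enumerate}
\item[(a)] For each $a\in\A$ there is a non-empty component $\I_a$ of $\I$, on which $R(h)=c_a+h\cdot a$. There are no others.
\item[(b)] The bound \eqref{eq:FM} holds at every $h\in\I$.
\item[(c)] Let $d\ge2$. Suppose that none of the $|t_{0,a}|$ is almost surely constant, or else that all amplitudes are uniformly distributed on circles about $0$. If $\max_a(c_a+h\cdot a)$ is attained at both ends of an edge of $\Delta$, then $h$ is an interior point of $\supp\sigma$.
\end{enumerate}
\end{thm}

Part (c) applies to $h=0$ when the amplitudes are identically distributed, however strong the disorder. For the chain its last hypothesis would describe the critical point, which has thus become an open phase. By (b), $\sigma_\eta(h)=O(\eta^\kappa)$ at each $h\in\I$. The bound \eqref{eq:FM} also implies that $0$ is not an eigenvalue and that the Fermi projection decays exponentially in the mean \cite{AG}. These are the bulk hypotheses of \cite{GS}, which on these lattices hold wherever $\sigma$ vanishes.

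Finally let $\A=\{0,e_1,\dots,e_d\}$ and consider a cube of side $M$, periodic in the directions $2,\dots,d$. In terms of the layers $n=x_1$,
\[
(S_h\psi)_n=A_n\psi_{n-1}+B_n\psi_n\,.
\]
This is the chain of \cite{GS} with $N=M^{d-1}$ channels. Let $T=T_1\cdots T_M$ with $T_n=-A_n^{-1}B_n$, and let $e^{M\chi_i}$ be the singular values of $T$. The Landauer conductance between ideal leads is \cite{BMSA}
\[
\mathcal G_M(h)=\sum_{i=1}^N\cosh^{-2}(M\chi_i)\,.
\]

\begin{thm}[Ohm's law]\label{thm:ohm}
For $\varphi\in C_c^\infty(\R^d)$,
\[
\lim_{M\to\infty}M^{2-d}\int\varphi(h)\,\mathcal G_M(h)\,\dif h=\int\varphi\,\dif\sigma^{11}
\]
in $L^1$ of the disorder. If $h\in\I$, then for some $c>0$ the probability that $\mathcal G_M(h)\le e^{-cM}$ tends to one.
\end{thm}

The same holds in the other directions. By Theorem~\ref{thm:main}, the sum of the $d$ conductances is either exponentially small at $h$, or of the exact order $M^{d-2}$ on average over any small neighborhood of $h$.

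\section{Imaginary gauge transformations}\label{sec:gauge}

We first record how Assumption~\ref{ass:1} is used. Let $D\neq0$ be a polynomial in the amplitudes which is \emph{multi-affine}, i.e.\ of degree at most one in each. For a single amplitude $t$ we have $\E\log|\alpha t+\beta|\ge\log|\alpha|-C$. By induction, $\log|D|$ is integrable. Moreover $\partial_t\log D$ is either $0$ or $1/(t-z)$, with $z$ depending only on the other amplitudes. Hence
\begin{equation}\label{eq:logder}
\E\,|\partial_t\log D|^q\le C\,,
\end{equation}
with $C$ independent of $D$.

\subsection{Finite volume}

A \emph{gauge} is a real function $\theta$ on the sites. Its gradient on the bond $(y,a)$ is
\[
s_{y,a}=\theta((y-a)^+)-\theta(y^-)\,.
\]
The operator $S^\theta=e^\theta Se^{-\theta}$ has amplitudes $t_{y,a}e^{-s_{y,a}}$, and $H^\theta$ is formed from it as in \eqref{eq:H}. The gauge $\theta=h\cdot x$ gives $S_h$. For a finite set $\Lambda$ of cells, let $S^\theta_\Lambda$ be the square truncation and put
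\[
f^\circ_\Lambda(\eta,\theta)=\tfrac12\log\det(|S^\theta_\Lambda|^2+\eta^2)\,,\qquad
f_\Lambda(\eta,\theta)=f^\circ_\Lambda(\eta,\theta)+\sum_{y\in\Lambda}s_{y,0}\,.
\]
Both are unchanged when a constant is added to $\theta$.

\begin{lem}\label{lem:f}
\begin{enumerate}
\item[(a)] $f_\Lambda$ is convex in $\theta$. Its second derivative in the direction $w$ is
\[
\eta^2\sum_{u,v}|(H^\theta_\Lambda-i\eta)^{-1}(u,v)|^2\,(w(u)-w(v))^2\,.
\]
\item[(b)] If $|w|\le K$, then $f_\Lambda(\eta,\theta+w)\ge f_\Lambda(\eta e^{-2K},\theta)$.
\item[(c)] $f^\circ_\Lambda(\eta,\theta')-f^\circ_\Lambda(\eta,\theta)\le\sum_b(s_b-s'_b)_+$, the sum being over the bonds in $\Lambda$.
\item[(d)] Let $\zeta(\lambda)=\dist(\lambda,2p\Z)$ with $p>0$. For any gauges $\theta,\xi$,
\[
f_\Lambda(\eta,\theta+\zeta(\xi))+f_\Lambda(\eta,\theta-\zeta(\xi))\le f_\Lambda(\eta,\theta+\xi)+f_\Lambda(\eta,\theta-\xi)\,.
\]
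\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $W\psi=(\eta\psi,S_\Lambda\psi)$. Then $f_\Lambda=\frac12\log\det(W^*e^{2\theta}W)-\sum_y\theta(y^-)$, so that
\begin{equation}\label{eq:hess}
\frac{\partial^2f_\Lambda}{\partial\theta(u)\,\partial\theta(v)}=2\big(\delta_{uv}Q(v,v)-|Q(u,v)|^2\big)\,,
\end{equation}
where $Q$ is the orthogonal projection onto the range of $e^\theta W$. With $X=S^\theta_\Lambda$, $K_+=(X^*X+\eta^2)^{-1}$ and $K_-=(XX^*+\eta^2)^{-1}$ we have
\[
Q=\begin{pmatrix}\eta^2K_+&\eta K_+X^*\\ \eta XK_+&1-\eta^2K_-\end{pmatrix},\qquad
(H^\theta_\Lambda-i\eta)^{-1}=\begin{pmatrix}i\eta K_+&K_+X^*\\ XK_+&i\eta K_-\end{pmatrix}.
\]
Off the diagonal, the moduli of the entries differ by the factor $\eta$. The formula follows from $\sum_u|Q(u,v)|^2=Q(v,v)$.

(b,c) By the Cauchy--Binet formula,
\[
e^{2f^\circ_\Lambda}=\sum_{I,J}\eta^{2|\Lambda\setminus J|}\,|\det S^\theta(I,J)|^2\,,
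\]
where $I,J\subset\Lambda$ are sets of rows and columns of equal size. In $e^{2f_\Lambda}$ the term $(I,J)$ depends on $\theta$ through the factor $\exp\big(2\sum_{\Lambda\setminus J}\theta(x^+)-2\sum_{\Lambda\setminus I}\theta(y^-)\big)$, which gives (b). If a minor does not vanish, some set of bonds matches $I$ with $J$. Then $\det S^\theta(I,J)=e^{-\sum s_b}\det S(I,J)$, with the sum over that matching. This gives (c).

(d) Call the right side $\mathcal E(\xi)$. It is invariant under $\xi\mapsto\pm\xi+\mathrm{const}$. The mixed derivatives \eqref{eq:hess} are non-positive, so $f_\Lambda(\theta_1\vee\theta_2)+f_\Lambda(\theta_1\wedge\theta_2)\le f_\Lambda(\theta_1)+f_\Lambda(\theta_2)$. For $\theta_{1,2}=\theta\pm\xi$ this says $\mathcal E(|\xi|)\le\mathcal E(\xi)$. After adding a multiple of $2p$ we have $0\le\xi\le2^kp$ on $\Lambda$ for some $k\geq 1$. If $k\ge2$, the fold $\xi\mapsto|\xi-2^{k-1}p|$ lowers $k$ by one and preserves $\zeta(\xi)$. If $k=1$, then $\zeta(\xi)=p-|\xi-p|$. None of these operations increases $\mathcal E$.
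\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kubo}]
Along cubes $\Lambda\uparrow\Z^d$ we have $|\Lambda|^{-1}\E f_\Lambda(\eta,h\cdot x)\to F_\eta(h)$, by polynomial approximation of the logarithm. By Lemma~\ref{lem:f}(a) and the Combes--Thomas estimate, the Hessians in $h$ converge locally uniformly to $\sigma_\eta/2$. Thus $F_\eta$ is convex and has that Hessian. The monomial $\prod_yt_{y,0}$ has coefficient one in $\det S_{h,\Lambda}$. Hence $\E f_\Lambda\ge\E\log|\det S_{h,\Lambda}|\ge-C|\Lambda|$. So $F_\eta$ decreases to a finite convex function, locally uniformly. The Hessians converge as distributions and, being non-negative, as measures.
\end{proof}

\subsection{Stationary gauges}

A random gauge is \emph{stationary} if the joint law of $(t,s)$ is translation invariant, and $s$ is integrable and bounded below by a constant. Then $H^\theta$ is bounded. The \emph{slope} $h$ of the gauge is defined by $\E[\theta(x^+)-\theta(0^+)]=h\cdot x$. Let $n_\theta$ be the expected spectral measure of $|H^\theta|$ at a site. It is the same on both sublattices, since $X^*X$ and $XX^*$ are isospectral for $X=S^\theta_\Lambda$. As above,
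\[
\Phi_\eta(\theta):=\lim_{\Lambda\uparrow\Z^d}\frac{\E f_\Lambda(\eta,\theta)}{|\Lambda|}=\frac12\int\log(\lambda^2+\eta^2)\,n_\theta(\dif\lambda)+\E s_{0,0}\,.
\]

\begin{lem}\label{lem:lower}
Let $\theta$ be stationary with slope $h$. Then $\Phi_\eta(\theta)\ge R(h)$ for all $\eta>0$. If $\Phi_\eta(\theta)\le R(h)+\varepsilon$, then $n_\theta([0,\eta])\le3\varepsilon$, and with probability at least $1-CL^d\varepsilon$
\begin{equation}\label{eq:noquasi}
\|H^\theta\psi\|\ge\tfrac\eta2\|\psi\|\qquad\text{for all $\psi$ supported in }B_{2L}\,.
\end{equation}
\end{lem}

\begin{proof}
Replacing $s$ by $\E[s\,|\,t]$ preserves the slope and, by convexity, does not increase $\Phi_\eta$. For the first claim we may thus assume that $s$ is a function of $t$, and hence ergodic. Let $\bar\theta(x^\pm)$ be the mean of $\theta(z^+)$ over $z\in x+B_\rho$, and write
\begin{equation}\label{eq:decomp}
\theta=\bar\theta+w\,.
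\end{equation}
The field $w$ is itself stationary and integrable. By the ergodic theorem, the gradient of $\bar\theta$ tends in $L^1$ to that of $h\cdot x$ as $\rho\to\infty$. Let $w_K$ be the truncation of $w$ at $\pm K$. For $\rho$ and then $K$ large, the gradient of $\theta'=h\cdot x+w_K$ is as close to $s$ in $L^1$ as we wish. By Lemma~\ref{lem:f}(c), $\Phi_\eta(\theta')$ is then close to $\Phi_\eta(\theta)$. By Lemma~\ref{lem:f}(b), $\Phi_\eta(\theta')\ge F_{\eta e^{-2K}}(h)\ge R(h)$.

Applying the first claim with $\eta'\downarrow0$ yields
\[
\frac{\log2}2\,n_\theta([0,\eta])\le\frac12\int\log(1+\eta^2/\lambda^2)\,n_\theta(\dif\lambda)\le\Phi_\eta(\theta)-R(h)\,.
\]
If \eqref{eq:noquasi} fails for a unit vector $\psi$, then $\|1_{[0,\eta]}(|H^\theta|)\psi\|^2\ge3/4$. The trace of this projection over $B_{2L}$ is then at least $3/4$, and Markov's inequality applies.
\end{proof}

\section{A Wegner estimate up to gauge}\label{sec:wegner}

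For $z\in\C^d$ let $S^{(M)}_z$ be the matrix $S_z$ of \eqref{eq:H} on the torus $(\Z/M\Z)^d$, with independent amplitudes. Put $\alpha=q/(2d+1)$.

\begin{prop}\label{prop:corr}
For each $h$ there is a stationary gauge $\theta_h$ of slope $h$, which is a function of $t$ and vanishes at $0^+$, such that
\begin{enumerate}
\item[(a)] $\Phi_\eta(\theta_h)\le R(h)+C\eta^\alpha$ for $0<\eta\le1$;
\item[(b)] almost surely, $\max_{u\in B_L}|\theta_h(u)-h\cdot u|=o(L)$.
\end{enumerate}
Moreover, as $M\to\infty$ and uniformly in real $k$ with $|k|\le2\pi/M$,
\begin{equation}\label{eq:szego}
\E\,\big|M^{-d}\log|\det S^{(M)}_{h+ik}|-R(h)\big|\to0\,.
\end{equation}
\end{prop}

It suffices to treat $h=0$, since one can absorb $e^{h\cdot a}$ into the amplitudes and add $h\cdot x$ to the gauge.

\begin{proof}[Proof of (a) and \eqref{eq:szego}]
Fix any sequence $k_M\to0$. In this proof $S$ stands for $S^{(M)}_{ik_M}$, and the phases are absorbed into the amplitudes. Let $\psi=S^{-1}\mathbf 1$, where $\mathbf 1$ is the constant function. Both $\det S$ and $\psi(x)\det S$ are multi-affine. They are not identically zero, as one sees at $S=1$. We may thus define
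\[
\theta(x^+)=-\log|\psi(x)|\,,\qquad\theta(y^-)=-\log\max_{a\in\A}|\psi(y-a)|\,.
\]
This gauge is integrable and covariant under translations of the torus. Its gradient satisfies $s\ge0$, and $m_M=\E s_{y,a}$ is independent of $y$ and $a$. From $\partial\psi(x)/\partial t_{y,a}=-S^{-1}(x,y)\psi(y-a)$ we obtain
\[
|(S^\theta)^{-1}(x,y)|=\max_{a\in\A}\Big|\frac{\partial\log\psi(x)}{\partial t_{y,a}}\Big|\,.
\]
So \eqref{eq:logder} gives, for all $x,y$ and $M$,
\begin{equation}\label{eq:apriori}
\E\,|(S^\theta)^{-1}(x,y)|^q\le C\,.
\end{equation}

We next count the singular values of $S^\theta$ below $\eta\le1$. Let $\ell=\lceil\eta^{-\alpha}\rceil$. If $\ell\le M$, partition the torus into boxes with sides between $\ell$ and $2\ell$. Call a box $\Lambda$ regular if $\sum_{x,y\in\Lambda}|(S^\theta)^{-1}(x,y)|\le1/\eta$. By \eqref{eq:apriori} this fails with probability at most $C\ell^{2d}\eta^q$. If $\phi$ is supported in a regular box, at distance more than $r$ from its complement, then $S^\theta\phi$ is supported in the same box and $\|S^\theta\phi\|\ge\eta\|\phi\|$. The inequality extends to sums over boxes by orthogonality. By the min-max principle, the expected fraction of singular values below $\eta$ is at most
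\[
C(\ell^{-1}+\ell^{2d}\eta^q)\le C\eta^\alpha\,.
\]
If $\ell>M$, the same follows by using the torus as the only box. We integrate $\frac12\log(1+\eta^2/\lambda^2)$ against this distribution and use $\log|\det S^\theta|=\log|\det S|-\sum_ys_{y,0}$. The result is
\begin{equation}\label{eq:torus}
\tfrac12M^{-d}\,\E\log\det(|S^\theta|^2+\eta^2)+m_M\le R_M+C\eta^\alpha\,,
\end{equation}
where $R_M=M^{-d}\E\log|\det S|\le C$. Taking $\eta=1$ shows that $m_M$ is bounded.

Extend $(t,s)$ periodically to $\Z^d$. Choose a subsequence along which $R_M$ tends to its lower limit $R_*$, the means $m_M$ tend to some $m$, and $(t,s)$ converges in law. The limit $(t,s')$ is stationary and $t$ has the original law. The field $s'\geq 0$ is a gradient, since this is a closed condition on each cycle. By Fatou's lemma, $\E s'_{y,a}\le m$. We restore any lost mean by setting
\[
s_{y,a}:=\E[s'_{y,a}\,|\,t]+(m-\E s'_{y,a})\,.
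\]
Constants and averages of gradients are gradients. So this defines a stationary gauge $\theta_0$. It has $s\geq 0$ and $\E s_{y,a}=m$, and hence slope $0$.

The operators in \eqref{eq:torus} are uniformly bounded, so its first term converges to the corresponding quantity for $s'$. Conditioning does not increase that quantity, by convexity. Adding a non-negative gradient does not either, by Lemma~\ref{lem:f}(c). Together with Lemma~\ref{lem:lower} this gives
\[
R(0)\le\Phi_\eta(\theta_0)\le R_*+C\eta^\alpha\,.
\]
On the other hand $M^{-d}\log|\det S|\le\frac12M^{-d}\log\det(|S|^2+\eta^2)$. The right side tends to $F_\eta(0)$ in $L^1$, by polynomial approximation and the law of large numbers. Thus the positive part of $M^{-d}\log|\det S|-R(0)$ tends to zero in $L^1$, and $R_*=R(0)$. Both claims follow.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\theta=\theta_0$. We proceed in four steps.

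\emph{Sublinearity in the mean.} Apply the Poincar\'e inequality to $\bar\theta$ in \eqref{eq:decomp}, and the ergodic theorem to the modulus of its gradient and to $|w|$. Letting $\rho\to\infty$ after $L\to\infty$, we find almost surely
\begin{equation}\label{eq:L1}
\min_{\lambda_0\in\R}\;L^{-d-1}\sum_{u\in B_{2L}}|\theta(u)-\lambda_0|\to0\,.
\end{equation}

\emph{Matchings.} Let $Y(u)=1+\langle\delta_u,\log_-|H^\theta|\,\delta_u\rangle$, where $\log_-=\max(-\log,0)$. By (a) and Lemma~\ref{lem:lower}, $n_\theta([0,\eta])\le C\eta^\alpha$. So all moments of $Y$ are finite. Let $U$ be a finite set of sites in one sublattice, and let $X$ be the compression of $(H^\theta)^2$ to $U$. Jensen's inequality, applied to each eigenvector of $X$, gives $\log\det X\ge-2\sum_UY$. By Cauchy--Binet,
\[
(\det X)^{1/2}\le\sum_\pi\prod_{b\in\pi}|t_b|e^{-s_b}\,,
\]
where $\pi$ runs over the sets of $|U|$ disjoint bonds covering $U$. There are at most $|\A|^{|U|}$ of these. Hence one of them satisfies
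\begin{equation}\label{eq:match}
\sum_{b\in\pi}s_b\le C\sum_UY\,.
\end{equation}

\emph{An energy inequality.} Let $\chi:\Z^d\to[0,1]$ vanish outside a box $B$ and vary by at most $\beta$ across a bond. Let $\vartheta=(\theta-\lambda)_+$ and $w=\chi\vartheta$. Write $\nabla$ for the gradient, oriented like $s$. Since $s\ge0$, we have $0\le\nabla\vartheta\le s$. Let $\chi_b$ be the smaller value of $\chi$ at the ends of $b$. Then
\[
\nabla_bw=\chi_b\nabla_b\vartheta+e_b\,,\qquad\sum_b|e_b|\le C\beta\sum_B\vartheta\,.
\]
In particular $\sum_b|\nabla_bw|\le\sum_b\nabla_bw+2\sum_b|e_b|$. Choose $\pi$ as in \eqref{eq:match} for the $+$ sites of $\supp w$. As all degrees are equal and $w\ge0$,
\[
\frac1{|\A|}\sum_b\nabla_bw=\sum_xw(x^+)-\sum_yw(y^-)\le\sum_{b\in\pi}\nabla_bw\le\sum_{b\in\pi}s_b+\sum_b|e_b|\,.
\]
The isoperimetric inequality on our connected periodic graph gives $\sum w\le C|\supp w|^{1/d}\sum_b|\nabla_bw|$. Therefore
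\begin{equation}\label{eq:cacc}
\sum w\le C|\supp w|^{1/d}\Big(\sum_{\supp w}Y+\beta\sum_B\vartheta\Big)\,.
\end{equation}

\emph{Iteration.} Fix $\varepsilon>0$ and let $\lambda_0$ attain the minimum in \eqref{eq:L1}. Put
\[
\lambda_n=\lambda_0+\varepsilon L(1-2^{-n})\,,\quad B^n=B_{L(1+2^{-n})}\,,\quad J_n=L^{-d-1}\sum_{B^n}(\theta-\lambda_n)_+\,.
\]
Use \eqref{eq:cacc} with $\lambda=\lambda_{n+1}$, $B=B^n$, $\chi=1$ on $B^{n+1}$ and $\beta=C2^n/L$. Here $|\supp w|\le L^d2^{n+1}J_n/\varepsilon$. Almost surely $\sum_{B_{2L}}Y^{2d}\le CL^d$ and $J_n\le J_0\le1$ for large $L$. H\"older's inequality then gives
\[
J_{n+1}\le C_\varepsilon(2^nJ_n)^{1/d}\big((2^nJ_n)^{1-1/2d}+2^nJ_n\big)\le C'_\varepsilon\,4^nJ_n^{1+1/2d}\,.
\]
If $J_0$ is below a constant depending on $\varepsilon$, induction yields $J_n\le4^{-2dn}J_0$. By \eqref{eq:L1} that is the case for large $L$. Hence $\theta\le\lambda_0+\varepsilon L$ on $B_L$. The same argument for $-\theta$, with the sublattices exchanged, gives $\theta\ge\lambda_0-\varepsilon L$.
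\end{proof}

\section{Proof of sharpness}\label{sec:proof}

The measure $\sigma$ vanishes near a point if and only if $R$ is affine there. We prove that this is equivalent to localization, taking the point to be $h=0$.

\subsection{Zero conductivity implies localization}

Let $R$ be affine on a ball containing the points $\pm\delta e_j$, and set
\[
\mu=\delta/d\,,\qquad W_y(u)=e^{-\mu|u-y|_1}\,.
\]

\begin{lem}\label{lem:carleman}
Almost surely there is a sequence $\gamma_L=o(L)$ such that, for all large $L$, all $y\in B_L$ and all $\psi$ supported in $B_{2L}$,
\begin{equation}\label{eq:carleman}
\|W_y\psi\|\le e^{\gamma_L}\|W_yH\psi\|\,.
\end{equation}
\end{lem}

\begin{proof}
Write the gauges of Proposition~\ref{prop:corr} as $\theta_{\pm\delta e_j}=\beta_j\pm\xi_j$. Let $\zeta$ be as in Lemma~\ref{lem:f}(d), with $p=5\delta L$. Let $\tau$ be uniform on $(\R/2p\Z)^d$ and independent of $t$. Define
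\[
\Theta^\pm=\frac1d\sum_{j=1}^d\big(\beta_j\pm\zeta(\xi_j+\tau_j)\big)\,.
\]
These are stationary gauges. Indeed, a translation changes the normalization of $\xi_j$ by a constant, which is absorbed by $\tau_j$. Also, as $\zeta$ is $1$-Lipschitz, the gradient of the $j$-th term lies between those of $\theta_{\delta e_j}$ and $\theta_{-\delta e_j}$. Both gauges have slope $0$, because $\zeta$ is bounded. By Lemma~\ref{lem:f}(a,d) and Proposition~\ref{prop:corr}(a),
\begin{align*}
\Phi_\eta(\Theta^+)+\Phi_\eta(\Theta^-)&\le\frac1d\sum_j\big(\Phi_\eta(\theta_{\delta e_j})+\Phi_\eta(\theta_{-\delta e_j})\big)\\
&\le\frac1d\sum_j\big(R(\delta e_j)+R(-\delta e_j)\big)+C\eta^\alpha=2R(0)+C\eta^\alpha\,,
\end{align*}
with $C$ independent of $L$. The last equality is the only use of $\sigma=0$. By Lemma~\ref{lem:lower} each term on the left is at least $R(0)$. So each is at most $R(0)+C\eta^\alpha$.

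Take $\eta=e^{-\sqrt L}$. Then \eqref{eq:noquasi} holds for both $\Theta^\pm$, except with probability $CL^de^{-\alpha\sqrt L}$ in $(t,\tau)$. By Markov's inequality and the Borel--Cantelli lemma, for almost every $t$ and all large $L$ the exceptional $\tau$ make up a fraction less than $L^{-2d}$. Every unit ball then contains a $\tau$ which is not exceptional. Given $y\in B_L$, choose one within distance $1$ of $-\delta y$. By Proposition~\ref{prop:corr}(b),
\[
\Theta^\pm(u)=\pm\mu|u-y|_1+o(L)\,,
\]
uniformly in $y\in B_L$ and $u\in B_{2L+r}$. Now $S^{\Theta^-}=e^{\Theta^-}Se^{-\Theta^-}$ and $(S^{\Theta^+})^*=e^{-\Theta^+}S^*e^{\Theta^+}$. So \eqref{eq:noquasi} for $\Theta^-$ gives \eqref{eq:carleman} for $\psi$ on the $+$ sublattice, and \eqref{eq:noquasi} for $\Theta^+$ gives it on the other one.
\end{proof}

We construct $G$ by duality. Let $v$ be a site in the cell $y\in B_L$. By \eqref{eq:carleman}, the functional $W_yH\psi\mapsto\psi(v)$ has norm at most $e^{\gamma_L}$. Hence there is $\phi^L_v$ with
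\begin{equation}\label{eq:dual}
\langle\phi_v^L,H\psi\rangle=\psi(v)\quad(\supp\psi\subset B_{2L})\,,\qquad|\phi^L_v(u)|\le e^{\gamma_L-\mu|u-v|}\,.
\end{equation}
In particular $H\phi^L_v=\delta_v$ on $B_{2L}$. Let $\psi$ be the restriction of $\phi_v^{L+1}-\phi_v^L$ to $B_{2L}$. Then $H\psi$ is supported within distance $r$ of the boundary of $B_{2L}$. For $u\in B_L$ and large $L$, \eqref{eq:dual} gives
\[
|\phi_v^{L+1}(u)-\phi_v^L(u)|=|\langle\phi^L_u,H\psi\rangle|\le e^{o(L)-2\mu L}\le e^{-\mu L}\,.
\]
So $G(u,v)=\lim_L\phi_v^L(u)$ exists, and $HG=1$. Let these estimates hold for $L\ge L_0$, and take $L=\max(|u|,|v|,L_0)$. Then
\[
|G(u,v)|\le e^{\gamma_L-\mu|u-v|}+Ce^{-\mu L}\,,\qquad\tfrac12|u-v|\le L\le L_0+|v|+|u-v|\,.
\]
This is \eqref{eq:loc} with rate $\mu/2$.

\subsection{Localization implies zero conductivity and an integer index}\label{sec:converse}

Given $\gamma>0$, call a site $v$ \emph{$L$-good} if there is $\psi_v$, supported within distance $L$ of $v$, with
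\begin{equation}\label{eq:good}
\|\psi_v\|\le e^{\gamma L/4}\,,\qquad\|H\psi_v-\delta_v\|\le e^{-\gamma L}\,.
\end{equation}
This depends only on the amplitudes within distance $L+r$. Let $H$ be localized with rate $\mu$, and take $\gamma=\mu/2$. Truncating the columns of $G$ shows that all sites of $B_L$ are $L$-good with probability tending to one.

Let $t$ and $t'$ be independent samples on the tori of sides $M$ and $2M$, extended periodically. Let $t''_{y,a}$ equal $t_{y,a}$ for $y_1<0$ and $t'_{y,a}$ for $y_1\ge0$. Put $L=\lfloor M/7\rfloor$. On every translate of $B_{3L}$, each of the three configurations has the original law. Up to repetitions, a number of translates of $B_L$ that is bounded in $M$ accounts for all sites. So with probability tending to one, \emph{all sites are $L$-good in all three configurations}.

On that event choose the $\psi_v$ in accordance with the periodicities. They form a bounded matrix $\Gamma$ such that $H\Gamma-1$ has range $L+r$ and entries at most $e^{-\gamma L}$. For $|h|_1\le\gamma/2$, conjugation by $e^{\pm h\cdot x}$ leaves this error of norm $O(L^de^{-\gamma L/2})$. Hence $S_h$ and $S_h^*$ have right inverses, and $S_h$ is invertible. This holds on $\Z^d$ as well as on the cylinder $\Z\times(\Z/2M\Z)^{d-1}$.

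By Bloch decomposition, $D(z)=\det S^{(M)}_z$ has no zeros with $|\operatorname{Re}z|_1\le\gamma/2$. It is a Laurent polynomial in the $e^{Mz_j}$. Let $w_M(t)\in\Z^d$ consist of its winding numbers in these variables, and let $r_M(h)$ be the mean of $M^{-d}\log|D(h+ik)|$ over $k\in[0,2\pi/M]^d$. Differentiating under the integral gives
\begin{equation}\label{eq:ronkin}
r_M(h)=r_M(0)+M^{1-d}\,w_M(t)\cdot h\,,\qquad(|h|_1\le\gamma/2)\,.
\end{equation}
By \eqref{eq:szego}, $r_M(h)\to R(h)$ in probability. Thus $R$ is affine near $0$, and $M^{1-d}w_M\to\nu=\nabla R(0)$ in probability.

It remains to show that $\nu_1$ is an integer, the other components being alike. The function $r_M$ does not change if $t$ is regarded as having period $2M$. So $w_{2M}(t)=2^{d-1}w_M(t)$. On the cylinder, the operator $S$ of $t''$ is a finite rank perturbation of the direct sum of two block Toeplitz operators, on opposite half-lines. By the Gohberg--Krein theorem \cite{BS}, a block Toeplitz operator with continuous invertible symbol has index minus the winding number of the determinant. As $S$ is invertible, the two winding numbers agree:
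\[
w_{2M}(t')_1=2^{d-1}w_M(t)_1\,.
\]
This holds with probability tending to one, and the two sides are independent (set them to $0$ where undefined). Independent integer random variables that agree with probability $1-\varepsilon$ take a common fixed value, each with probability at least $1-2\varepsilon$. Hence there are integers $N(M)$ such that $w_M(t)_1=N(M)$ with probability tending to one, and $N(2M)=2^{d-1}N(M)$ for all large $M$. By repeated doubling, $N(M)=\nu_1M^{d-1}$ for all large $M$. Since $M^{d-1}$ and $(M+1)^{d-1}$ are coprime, $\nu_1\in\Z$.

Finally $R(h)\le C+\max_ah\cdot a$, so all slopes of the convex function $R$ lie in $\Delta$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{The metallic phase}\label{sec:metal}

\subsection{The phase diagram}

Under Assumption~\ref{ass:2} every element of $\A$ is a vertex of $\Delta$. Relabeling the $+$ sites moves any given element to $0$. This changes $R$ by a linear function and does not affect localization. Since $0$ is a vertex, $S$ is triangular and has the formal two-sided inverse
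\begin{equation}\label{eq:paths}
g(x,y)=\sum\frac{(-1)^n}{t_{y,0}}\prod_{i=1}^n\frac{t_{x_i,a_i}}{t_{x_i,0}}\,.
\end{equation}
The sum is over the paths $y=x_0,\dots,x_n=x$ with steps $a_i=x_i-x_{i-1}\in\A\setminus\{0\}$. These are self-avoiding and have at most $C|x-y|$ steps, so
\begin{equation}\label{eq:crude}
\E\,|g(x,y)|^q\le C^{1+|x-y|}\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:phases}(a)]
We have $\det S_{h,\Lambda}=\prod_\Lambda t_{y,0}$, whence $R\ge c_0$. Consider the region where $h\cdot b<-K$ for all $b\in\A\setminus\{0\}$. For large $K$, \eqref{eq:crude} shows that the $q$-th moment of $g_h(x,y)=e^{h\cdot(x-y)}g(x,y)$ decays exponentially there. So $H_h$ is localized, and $G$ has the off-diagonal blocks $g_h$ and $g_h^*$. By Theorem~\ref{thm:main}, $R$ is affine on this region. The region contains a translate of an open cone, and $R$ is bounded on it. So $R$ is constant there. The constant is $c_0$, because $F_\eta(h)\to\frac12\E\log(|t_{0,0}|^2+\eta^2)$ as all $h\cdot b\to-\infty$.

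Thus the closed convex set $\{R=c_0\}$ has a non-empty interior $\I_0$, and likewise for each vertex $a$. At any $h\in\I$ the index is a vertex $a$. Then $h$ is an interior point of the set where $R(h)-h\cdot a$ is minimal, so $h\in\I_a$.
\end{proof}

We note that $G$ is given by $g_h$ \emph{throughout} $\I_0$. Indeed, the Green function at $h$ yields one at any nearby $h'$ by conjugation of its blocks with $e^{\pm(h'-h)\cdot x}$. The claim then follows from uniqueness and the connectedness of $\I_0$.

\begin{proof}[Proof of Theorem~\ref{thm:phases}(c)]
Let $x$ be reachable from $0$ by a path. Multiplied by a product of amplitudes $t_{z,0}$, the entry $g(x,0)$ becomes a non-zero multi-affine polynomial. So $m(x)=\E\log|g(x,0)|$ is finite. Since $\partial g(x,0)/\partial t_{y,0}=-g(x,y)g(y,0)$, \eqref{eq:logder} gives
\begin{equation}\label{eq:triangle}
\E\,\big|g(x,y)g(y,0)/g(x,0)\big|^q\le C\,.
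\end{equation}
It follows that $m(kx)\ge k(m(x)-C)$. For $h\in\I_0$ the sequence $g_h(kx,0)$ is almost surely bounded in $k$. The positive parts of $k^{-1}\log|g(kx,0)|$ are uniformly integrable by \eqref{eq:crude}. Fatou's lemma thus yields $\limsup m(kx)/k\le-h\cdot x$. Therefore
\begin{equation}\label{eq:mbound}
m(x)+h\cdot x\le C\qquad\text{for all $h$ in }\overline{\I_0}=\{R=c_0\}\,,
\end{equation}
with $C$ independent of $x$.

Let the edge in the statement be $[0,a]$, so that $c_0=c_a+h\cdot a$. Choose $b\in\A$ not parallel to $a$. We claim that
\begin{equation}\label{eq:gain}
m(na+b)-n(c_a-c_0)\to\infty\,,\qquad(n\to\infty)\,.
\end{equation}
Then \eqref{eq:mbound} fails at $h$, so $R(h)>c_0=\max_{a'}(c_{a'}+h\cdot a')$. The strict inequality between $R$ and the maximum persists near $h$. By (a), a neighborhood of $h$ is disjoint from $\I$, and Theorem~\ref{thm:main} applies.

To prove \eqref{eq:gain}, note that the only path from $0$ to $na$ is the straight one. So $X_n=\log|g(na,0)|$ and $X'_n=\log|g(na+b,b)|$ are independent copies of a sum of independent variables, with mean $n(c_a-c_0)-c_0$. Using \eqref{eq:triangle} with $y=na$ and with $y=b$,
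\[
m(na+b)\ge\E\max(X_n,X_n')-C=\E X_n+\tfrac12\E|X_n-X'_n|-C\,.
\]
If the moduli are random, the central limit theorem gives \eqref{eq:gain}.

If the amplitudes are uniform on circles, use that the circular mean of $\log|\alpha t+\beta|$ is at least $\log|\beta|$. Deleting all bonds of types other than $0,a,b$ therefore does not increase $m(na+b)$. There remain $n+1$ paths of equal modulus, each with its own bond of type $b$. So, with independent uniform phases $\omega_j$, the left side of \eqref{eq:gain} is at least
\[
\E\log\Big|\sum_{j=0}^n\omega_j\Big|-C=\E\log_+\Big|\sum_{j=1}^n\omega_j\Big|-C\to\infty\,.\qedhere
\]
\end{proof}

\subsection{Ohm's law}

\begin{proof}[Proof of Theorem~\ref{thm:ohm}]
The matrices $A_n,B_n$ are almost surely invertible. Put
\[
\Psi_M(h)=M^{-d}\Big(\sum_{n=1}^M\log|\det A_n|+\tfrac12\log\det(1+T^*T)\Big)\,.
\]
Since $A_n$ is proportional to $e^{h_1}$ and $B_n$ is independent of $h_1$,
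\begin{equation}\label{eq:landauer}
\partial_1\Psi_M=\frac1N\sum_i\frac1{1+e^{2M\chi_i}}\,,\qquad2\,\partial_1^2\Psi_M=M^{2-d}\mathcal G_M\,.
\end{equation}
We bound $\Psi_M$ on both sides. The torus determinant is $|\det S_h^{(M)}|=|\det(1-T)|\prod_n|\det A_n|$, and $(1-T)^*(1-T)\le2(1+T^*T)$. Hence
\[
\Psi_M\ge M^{-d}\log|\det S_h^{(M)}|-1/M\,.
\]
Next let $X=(X'\;X'')$ be the rectangular part of $S_h$ with rows in layers $1,\dots,M$, where $X'$ has the columns in layers $0,\dots,M-1$ and $X''$ those in layer $M$. Then $\det X'=\prod_n\det A_n$. The matrix $Z=-X'^{-1}X''$ maps $\psi_M$ to the solution $(\psi_0,\dots,\psi_{M-1})$, so $Z^*Z\ge T^*T$. From $\det XX^*=|\det X'|^2\det(1+Z^*Z)$ we get
\[
\Psi_M\le\tfrac12M^{-d}\log\det(XX^*+\eta^2)\,.
\]
The lower bound tends to $R(h)$ in $L^1$ by \eqref{eq:szego}, and the upper bound tends to $F_\eta(h)$. Thus $\Psi_M(h)\to R(h)$ in $L^1$. Also $\E|\Psi_M|$ is bounded locally uniformly in $h$, by the upper bound and by $\Psi_M\ge M^{-d}\sum_n\log|\det A_n|$. Integrating against $2\partial_1^2\varphi$ proves the first claim.

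Now let $h=0\in\I$. Extend the sample periodically and put $L=\lfloor M/7\rfloor$. As in Section~\ref{sec:converse}, all sites are $L$-good with probability tending to one. For a bounded function $\phi$ we then have
\[
\phi(v)=\langle\psi_v,H\phi\rangle-\langle H\psi_v-\delta_v,\phi\rangle\,.
\]
This first gives $\|\phi\|_\infty\le CL^de^{\gamma L/4}\|H\phi\|_\infty$. It then gives, for large $M$,
\begin{equation}\label{eq:interior}
|\phi(v)|\le e^{-\gamma L/2}\|H\phi\|_\infty\qquad\text{if $H\phi=0$ within distance $L$ of $v$.}
\end{equation}
Let $\omega$ be a right singular vector of $T$ for $e^{M\chi_i}$, of norm one. Define $\psi_n=T_{n+1}\cdots T_M\,\omega$ and $\tilde\psi_n=((T_{n+1}\cdots T_M)^*)^{-1}\omega$, so that $\langle\tilde\psi_n,\psi_n\rangle=1$. Apply \eqref{eq:interior} to $(\psi_n)_{0\le n\le M}$ on the $+$ sites, and to $((B_n^*)^{-1}\tilde\psi_n)_{1\le n\le M}$ on the $-$ sites, both extended by zero. Their images under $H$ are supported at the two ends and are bounded by $C(1+e^{M\chi_i})$ and $C(1+e^{-M\chi_i})$ respectively. At $n=\lfloor M/2\rfloor$ we obtain
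\[
1\le CNe^{-\gamma L}(1+e^{M\chi_i})(1+e^{-M\chi_i})\,.
\]
Hence $\cosh M\chi_i\ge e^{\gamma L/2}$ for all $i$, and the second claim follows.
\end{proof}

\begin{rem}
The first expression in \eqref{eq:landauer} is a smoothed fraction of negative exponents $\chi_i$. By convexity in $h_1$ it converges to $\partial_1R$ wherever that derivative exists. In this sense $\nu_1$ is the index of \cite{GS} per channel, and $\sigma^{11}/2$ is its rate of change with the dimerization.
\end{rem}

\section{Appendix}

We prove Theorem~\ref{thm:phases}(b). We may assume that $h=0\in\I_0$, so that $G$ is given by \eqref{eq:paths}.

\subsection{Fractional moments at zero energy}

Choose a linear form $n:\Z^d\to\Z$ with $1\le n(b)\le n_0$ on $\A\setminus\{0\}$. For large $L$ consider the slabs $\Sigma_j=\{jL\le n(x)<(j+1)L\}$. For $x,y\in\Sigma_j$, the entry $g(x,y)$ depends only on the $t_{z,a}$ with $z\in\Sigma_j$, and it vanishes unless $|x-y|\le rL$. Tile $\Z^d$ by cubes $Q$ of side $L$. Let
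\[
X_j(Q)=|\A|\,\|t\|_\infty\sum_{x,y}|g(x,y)|\,,
\]
where $y\in Q\cap\Sigma_j$ and $x\in\Sigma_j$ satisfy $n(y)<jL+n_0$ and $n(x)\ge(j+1)L-n_0$. Cutting the paths where they change slabs, we find for $x\in\Sigma_k$
\begin{equation}\label{eq:slabs}
|g(x,0)|\le\sum_{Q_0,\dots,Q_{k-1}}\ \prod_{j<k}X_j(Q_j)\ \sum_{y\in\Sigma_k}|g(x,y)|\,.
\end{equation}
At most $C_0^k$ sequences of cubes contribute, with $C_0$ independent of $L$. Factors from different slabs are independent.

By localization, $X_j(Q)\le e^{-cL}$ with probability $1-o(1)$ as $L\to\infty$, uniformly in $j$ and $Q$. By \eqref{eq:crude}, $\E X_j(Q)^q\le e^{CL}$. For $\kappa=K/L\le q/2$, the Cauchy--Schwarz and Jensen inequalities give
\[
\E X_j(Q)^\kappa\le e^{-cK}+o(1)\,e^{CK/q}\,.
\]
We take $K$ and then $L$ large, so that this is below $1/2C_0$. Then \eqref{eq:slabs} implies
\begin{equation}\label{eq:FM0}
\E\,|G(u,v)|^\kappa\le Ce^{-c|u-v|}\,.
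\end{equation}
In particular $\E\|G\delta_v\|^\kappa<\infty$. Also, for a small enough $\gamma$ in \eqref{eq:good} and all $L$, a site is $L$-good except with probability $Ce^{-cL}$.

\subsection{Uniformity in the broadening}

Let $\phi=(H-i\eta)^{-1}\delta_v$. From $HG\delta_v=\delta_v$ we get $\|\phi\|\le\|G\delta_v\|$. From $\phi(u)=\langle G\delta_u,H\phi\rangle$ we get
\[
|\phi(u)|\le|G(u,v)|+\eta\,\|G\delta_u\|\,\|G\delta_v\|\,.
\]
This proves \eqref{eq:FM}, with exponent $\kappa/2$, when $|u-v|\le K\log(1/\eta)$ for any fixed $K$. For $\eta$ bounded away from zero the Combes--Thomas estimate applies. It remains to treat small $\eta$ and $|u-v|\ge120L$, where now $L=\lceil\gamma^{-1}\log(1/\eta)\rceil$.

If $u'$ is $L$-good and $|u'-v|>L$, then $\langle(H+i\eta)\psi_{u'},\phi\rangle=0$. Hence by \eqref{eq:good}
\begin{equation}\label{eq:step}
|\phi(u')|\le C\eta^{3/4}\,\|1_{u'+B_{L+r}}\phi\|\,.
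\end{equation}
Tile $\Z^d$ by cubes of side $L$, and regard cubes as adjacent if they touch, also at a corner. Call a cube good if all sites in it and in the adjacent cubes are $L$-good. Let $\rho(u')$ be the least number of good cubes in a chain of adjacent cubes from $v$ to $u'$, and let $\Omega_n=\{\rho>n\}$. Between adjacent cubes $\rho$ changes by at most one, and it increases only on entering a good cube. So for $n\ge3$, \eqref{eq:step} applies to both ends of every bond leaving $\Omega_n$, and the boxes occurring there lie in $\Omega_{n-3}$. The imaginary part of $\langle1_{\Omega_n}\phi,(H-i\eta)\phi\rangle=0$ therefore gives
\[
\eta\|1_{\Omega_n}\phi\|^2\le CL^d\eta^{3/2}\|1_{\Omega_{n-3}}\phi\|^2\,.
\]
For small $\eta$ it follows that $\|1_{\Omega_n}\phi\|\le\eta^{1/5}\|1_{\Omega_{n-3}}\phi\|$. Since $\|\phi\|\le1/\eta$, we obtain $|\phi(u)|\le\eta^{\rho(u)/15-2}$.

Let $m=|u-v|/L\ge120$. If $\rho(u)\ge m/2$, the last bound is at most $e^{-c|u-v|}$. Otherwise there is a self-avoiding chain of $\lceil m\rceil$ cubes starting at $v$, at least half of which are not good. Goodness has a bounded range of dependence in units of $L$. So this event has probability at most $C^m(CL^de^{-cL})^{c'm}\le e^{-c''|u-v|}$. On it we use $|\phi(u)|\le\|G\delta_v\|$ and the Cauchy--Schwarz inequality. This proves \eqref{eq:FM}.\qed

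\end{document}
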